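\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\defined}{\triangleq}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\title{Bounds on inference with polynomially many large principal inertias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Small principal inertias between a hidden variable $X$ and an observation $Y$
limit how well functions of $X$ can be estimated. We study the converse: how
many principal inertias can be close to one while every function of $X$ with
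large min-entropy remains hard to guess? We show that the number can be a fixed
power of the alphabet size $m$. In the language of graphs, for every $\eps>0$ we
construct small-set expanders on $m$ vertices with $m^{\gamma(\eps)}$ eigenvalues
above $1-\eps$, where $\gamma(\eps)>0$. This answers a question of Arora, Barak
and Steurer, who proved the upper bound $m^{O(\eps)}$. The best earlier
construction known to us, the short code, has $m^{o(1)}$ such eigenvalues. Our
source combines the short code with algebraic curves that carry unusually many
functions of low degree, which we obtain from Drinfeld modules of large rank.
\end{abstract}

\section{Introduction}

An observer sees $Y$ and wishes to guess a function $f(X)$ of a hidden variable
$X$. For instance, $f(X)$ may be a key extracted from a physical source, and $Y$
a noisy reading of that source held by an adversary. Calmon \emph{et al.}\
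\cite{calmon13} bounded the observer's error from below using the principal
inertias of the joint distribution, and proposed the sum of the $k$ largest of
them as a measure of information.

Such bounds say little when the inertias are close to one. Does the observer
then actually learn something? If $k$ inertias are equal to one, some
$(k+1)$-valued function of $X$ can be recovered without error
\cite{witsenhausen}. Inertias equal to $1-\eps$ behave differently. If $X$
consists of $k$ uniform bits and $Y$ is obtained through a slightly noisy binary
symmetric channel, then $k$ inertias are close to one, yet every function of $X$
with sufficiently large min-entropy is hard to guess.

In this example $k$ is only logarithmic in the alphabet size $m$. Arora, Barak
and Steurer \cite{abs} showed that some restriction on $k$ is unavoidable: for
uniform $X$, once $k$ exceeds $m^{C\eps}$ with $C$ large, some event of vanishing
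probability can be detected reliably. This theorem underlies their subexponential
algorithms for Unique Games and small-set expansion. They asked whether
polynomially many large eigenvalues are really needed, since a much smaller
threshold would give faster algorithms. Barak \emph{et al.}\ \cite{shortcode}
proved that $\exp((\log m)^{\alpha})$ eigenvalues do not suffice, for an exponent
$\alpha=\alpha(\eps)<1$.

We prove that the threshold is polynomial. The proof has two parts. The first is
algebraic: over $\F_q$, with $q$ a power of two, we find curves with $N$ rational
points and an $\Omega_q(N)$-dimensional space of functions that each have only
$O(N\log q/q)$ poles. The second turns these curves into a source whose large
principal inertia components satisfy the same fourth-moment inequality as
low-degree polynomials in independent bits.

Section \ref{sec:overview} states the results and reviews earlier work. Section
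\ref{sec:source} defines the source and computes its principal inertias. Section
\ref{sec:moment} proves the fourth-moment inequality, and Section
\ref{sec:functions} deduces the error bounds. Section \ref{sec:conclusion} lists
what remains open. The curves are constructed in the appendix.

\section{Overview of main results and related work}
\label{sec:overview}

\subsection{Notation}

In our construction $X$ is uniform on a vector space $\calX$ over $\F_2$ with
$m$ elements, and $Y=X+W$ with $W$ independent of $X$. We call such a pair
\emph{additive}. Norms and inner products on $\calX$ refer to the uniform
probability measure $\mu$. The operator $(T\psi)(x)\defined\E[\psi(x+W)]$ is
symmetric. Its eigenfunctions are the characters $\chi_a(x)=(-1)^{a(x)}$, for $a$
in the dual space $\calX^*$. The \emph{principal inertias} of $(X,Y)$, as defined
in \cite{calmon13}, are the squares of the eigenvalues with $a\neq0$. For a
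function $f$ on $\calX$, let
\[
 P_e(f)\defined\min_{\hat f}\Pr\{\hat f(Y)\neq f(X)\}.
\]

A symmetric stochastic matrix is viewed as a regular weighted graph. The
\emph{expansion} of a nonempty set $S$ is the probability that one step, started
uniformly in $S$, leaves $S$. For an additive pair it is
$\Pr\{Y\notin S\mid X\in S\}$.

For function fields we follow \cite{stichtenoth}. If $G$ is an effective divisor,
$\calL(G)$ is the space of functions whose poles are bounded by $G$. A nonzero
member of $\calL(G)$ has at most $\deg G$ zeros. In power sums, $0^0=1$.

\subsection{Overview of main results}

\subsubsection{Estimating functions}

Our main theorem gives sources that resist guessing in the same way as
independent bits under binary symmetric noise. Their alphabet size is polynomial,
rather than exponential, in the number of large inertias.

\begin{thm}
\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every
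$\delta_0\in(0,1)$ there are $\gamma>0$ and infinitely many $m$ such that, for
every $\eps\in(0,1]$, some additive pair $(X,Y)$ with alphabet size $m$ satisfies
the following for all $\delta\in[\delta_0,1]$.
\begin{enumerate}
\item[(i)] At least $m^\gamma$ principal inertias are equal to $e^{-\eps}$.
\item[(ii)] If $\Pr\{f(X)=u\}\le\delta$ for every $u$, then
$P_e(f)\ge1-2\delta^{c\eps}$.
\item[(iii)] Every nonempty set of measure at most $\delta$ has expansion at
least $1-2\delta^{c\eps}$.
\end{enumerate}
One can take $\gamma=2^{-O(t^2\log^2t)}$, where $t$ is the least integer with
$2^t>5\lceil\frac14\ln(1/\delta_0)\rceil$.
\end{thm}

Thus the $k$-correlation of \cite{calmon13} can be at least $(1-\eps)k$ for all
$k\le m^\gamma$, while every function whose min-entropy exceeds a constant,
independent of $m$, is guessed incorrectly with probability at least $0.99$.

\subsubsection{Eigenvalues of small-set expanders}

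Let $\gamma^*(\eps)$ be the supremum of the exponents $\gamma\ge0$ for which the
following holds. For some $\delta>0$ and arbitrarily large $m$, there is a regular
weighted graph on $m$ vertices with at least $m^\gamma$ eigenvalues in
$[1-\eps,1]$, in which all nonempty sets of at most $\delta m$ vertices have
expansion at least $1/2$.

\begin{cor}
\label{cor:sse}
We have $\gamma^*(\eps)>0$ for every $\eps\in(0,1)$. As $\eps\to0$,
\[
 \exp\left(-O\left(\log^2\tfrac1\eps\,\left(\log\log\tfrac1\eps\right)^2\right)\right)
 \le\gamma^*(\eps)\le O(\eps).
\]
\end{cor}

The upper bound is due to \cite{abs}. Our contribution is the lower bound.

\subsection{Background}

Principal inertias and their uses in estimation and privacy are developed in
\cite{calmon13,calmon17}. When $\eps\log k$ is small, a converse to those
estimation bounds follows from higher-order Cheeger inequalities
\cite{lot,lrtv}. In the sharp form recently obtained by Li \cite{li}, $k$
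eigenvalues above $1-\eps$ give $k$ disjoint sets of expansion
$O(\sqrt{\eps\log k})$. We consider fixed $\eps$ and $k\to\infty$, where these
inequalities give no information. The relevant result there is the following
theorem of \cite{abs}: for an absolute constant $C$, a regular weighted graph on
$m$ vertices with at least $m^\gamma$ eigenvalues in $[1-\eps,1]$ contains a set
$S$ with
\begin{equation}
 |S|\le m^{1-\gamma/C}\quad\text{and expansion at most}\quad C\sqrt{\eps/\gamma}.
 \label{eq:abs}
\end{equation}

The closest earlier work is the short code of Barak, Gopalan, H\aa stad, Meka,
Raghavendra and Steurer \cite{shortcode}. They form a Cayley graph from the local
tests of a Reed--Muller code, use the optimal analysis of that test \cite{bkssz}
to identify the large eigenvalues, and obtain expansion from a fourth-moment
inequality. We follow this plan, and use their construction at constant size as
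an inner component. The correspondence between such graphs and testable codes is
studied further in \cite{gvz}. The short code is larger than polynomial because
products of $t$ linear forms on a $d$-dimensional space span about $d^t$
dimensions. Products of functions on our curves span only $O(d)$ dimensions.

Several other ideas are borrowed. Rotating Frobenius exponents to control products
in a binary image of an algebraic geometry code is due to Randriambololona
\cite{randriam}, who treated products of two codewords. Lemma \ref{lem:roots} is
Peterson's decoding method \cite{peterson}, applied over a function field. Curves
attached to Drinfeld modules with three terms, and the splitting of their
supersingular points, appear in \cite{bbgs,gekeler}. The functions that we put on
these curves are essentially Drinfeld modular forms of small weight \cite{bbp},
although we need none of that theory. We produce them with the Cartier operator,
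a standard source of sections in positive characteristic (see, e.g.,
\cite{mustata}).

\section{A source based on algebraic curves}
\label{sec:source}

The next theorem supplies all the algebraic geometry used in the construction.

\begin{thm}
\label{thm:curves}
Let $n\ge2$, $q=2^n$ and
\[
 c_n\defined\Big((2n+2)^{n-1}\,n!\prod_{i=1}^n(2^i-1)\Big)^{-1}=2^{-O(n^2)}.
\]
For arbitrarily large $N$ there are a function field $F$ in one variable over
$\F_q$, a set $Z$ of $N$ places of degree one, and an effective divisor $G$
supported outside $Z$, such that
\[
 \deg G\le\frac{2n+1}{q/2-1}\,N,\qquad \dim_{\F_q}\calL(G)\ge c_nN.
\]
\end{thm}
\begin{proof}
See the appendix.
\end{proof}

\begin{remark}
Riemann's inequality guarantees nonconstant functions only when $\deg G$ exceeds
the genus.By the Drinfeld--Vl\u{a}du\c{t} bound \cite{stichtenoth}, the genus is at least
$(1-o(1))N/(\sqrt q-1)$. We need $\deg G$ close to $N/q$, far below this value.
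\end{remark}

\subsection{Definition of the source}

Given $\delta_0$, set $r_0=\lceil\frac14\ln(1/\delta_0)\rceil$ and let $t\ge3$ be
the least integer with $2^t>5r_0$. Put
\[
 s=2\lceil\log_2t\rceil+10,\qquad n=ts,\qquad q=2^n,\qquad J=2^{n-s+1},
\]
and take $F,Z,G$ from Theorem \ref{thm:curves}. Note that $J\ge2^{2t}$. Since
$s\le6t$ and $2^s\ge1024t^2$, we have $J\deg G\le8(2n+1)2^{-s}N<N/2$. Therefore:
\begin{equation}
 \text{a member of $\calL(JG)$ that vanishes at $N/2$ or more places of $Z$ is zero.}
 \label{eq:zeros}
\end{equation}

Regard $\F_q$ as $\F_2^n$. By a \emph{flat} we mean an affine $\F_2$-subspace of
codimension $t$.

\begin{defn}
For a place $P\in Z$ and a flat $\Lambda$, define the \emph{test}
\[
 \tau_{P,\Lambda}:\calL(G)\to\F_2,\qquad
 \tau_{P,\Lambda}(u)\defined\mathbf 1\{u(P)\in\Lambda\}.
\]
A random test has $P$ and $\Lambda$ uniform and independent. The alphabet $\calX$
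is the $\F_2$-span of the tests. The noise $W$ is a sum of independent random
tests, whose number is Poisson with mean $\eps2^{t-2}$.
\end{defn}

The tests at one place span at most $q$ dimensions, so
\begin{equation}
 m=|\calX|\le2^{qN}. \label{eq:size}
\end{equation}
For $a\in\calX^*$, let $\wt(a)\defined2^t\Pr\{a(\tau)=1\}$, where $\tau$ is a
random test. The Poisson generating function gives
\begin{equation}
 T\chi_a=e^{-\eps\wt(a)/2}\chi_a. \label{eq:eigen}
\end{equation}

\subsection{Characters and power sums}

Every $a\in\calX^*$ has the form $a_A(x)=\sum_{u\in A}x(u)$ for some subset
$A\subseteq\calL(G)$. Define
\[
 h_{A,P}(y)\defined|\{u\in A:u(P)=y\}|\bmod2,\qquad
 p_j(A)\defined\sum_{u\in A}u^j\in\calL(jG).
\]
These objects are additive under symmetric difference of sets, and
\[
 a_A(\tau_{P,\Lambda})=\sum_{y\in\Lambda}h_{A,P}(y),\qquad
 p_j(A)(P)=\sum_{y\in\F_q}h_{A,P}(y)y^j.
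\]

Call a function $h:\F_q\to\F_2$ \emph{null} if it is a polynomial of degree at
most $n-t-1$ on $\F_2^n$. By Reed--Muller duality \cite[Ch.~13]{ms}, this holds
exactly when $h$ sums to zero on every flat. It is also equivalent to
\begin{equation}
 \sum_yh(y)y^j=0\quad\text{for all $0\le j<q$ with at most $t$ nonzero binary digits.}
 \label{eq:null}
\end{equation}
Indeed, each such $y^j$ is a product of at most $t$ maps that are $\F_2$-linear,
and a dimension count shows that they span the $\F_q$-valued polynomials of degree
at most $t$ on $\F_2^n$. In particular, $a_A=0$ if and only if $h_{A,P}$ is null
for every $P$.

For $j<2^t$, it follows from \eqref{eq:zeros} and \eqref{eq:null} that $a_A=0$
implies $p_j(A)=0$. So $p_j(A)$ depends only on $a=a_A$ for these $j$, and we
write it as $p_j(a)$. It is additive in $a$.

\begin{lem}
\label{lem:inertias}
At least $m^{c_n/q}$ principal inertias equal $e^{-\eps}$, and $m\to\infty$ as
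$N\to\infty$.
\end{lem}
\begin{proof}
A random flat contains a given point with probability $2^{-t}$. Hence
$\wt(a_{\{u\}})=1$ for all $u\in\calL(G)$. These functionals are nonzero, and they
are distinct because $p_1(a_{\{u\}})=u$. There are at least $2^{c_nN}$ of them.
Now apply \eqref{eq:size} and \eqref{eq:eigen}.
\end{proof}

The next lemma shows that a nonzero functional is detected at most places. Here we
need the full strength of the degree bound in Theorem \ref{thm:curves}.

\begin{lem}
\label{lem:distance}
If $h_{A,P}$ is null for at least $N/2$ places $P\in Z$, then $a_A=0$.
\end{lem}
\begin{proof}
If $j<J$ has at most $t$ nonzero binary digits, then $p_j(A)=0$ by
\eqref{eq:zeros} and \eqref{eq:null}. So the sum in \eqref{eq:null} vanishes for
$h=h_{A,P}$ at every $P\in Z$. Squaring that sum rotates the $n$ binary digits of
$j$ cyclically. A cyclic string of length $n=ts$ with at most $t$ ones contains
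$s-1$ consecutive zeros, so one of its rotations represents a number below
$2^{n-s+1}=J$. Thus \eqref{eq:null} holds in full at every place.
\end{proof}

\section{A fourth-moment bound for the large principal inertia components}
\label{sec:moment}

Let $d(h)$ be the Hamming distance from $h:\F_q\to\F_2$ to the null functions. We
use the theorem of Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman
\cite{bkssz} on Reed--Muller testing, for polynomials of degree $n-t-1$. It
provides an absolute constant $c_0\in(0,1]$, independent of $n$ and $t$, such that
for every $h$ and a uniform flat $\Lambda$,
\begin{equation}
 \Pr\Big\{\sum_{y\in\Lambda}h(y)=1\Big\}\ge c_0\min\{2^{-t}d(h),1\}.
 \label{eq:bkssz}
\end{equation}

Fix an integer $1\le r\le r_0$, and let
\[
 \Gamma_r\defined\{a\in\calX^*:\wt(a)\le c_0r/10\}.
\]
For $a=a_A\in\Gamma_r$, call $P$ \emph{good} if $d(h_{A,P})\le r$. By
\eqref{eq:bkssz}, the rejection probability at any other place is at least
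$c_0r2^{-t}$. Hence at least $0.9N$ places are good. At a good place, choose a set
$S_P(a)\subseteq\F_q$ of size at most $r$ such that
$h_{A,P}+\mathbf1_{S_P(a)}$ is null. Since $5r<2^t$,
\begin{equation}
 p_j(a)(P)=\sum_{y\in S_P(a)}y^j,\qquad 0\le j\le5r. \label{eq:local}
\end{equation}
We now assemble these local sets into one subset of an algebraic closure $\bar F$
of $F$.

\begin{lem}
\label{lem:roots}
For every $a\in\Gamma_r$ there is a set $\Sigma(a)\subset\bar F$ of size at most
$r$ such that
\[
 p_j(a)=\sum_{\sigma\in\Sigma(a)}\sigma^j,\qquad0\le j\le4r.
\]
\end{lem}
\begin{proof}
Write $p_j=p_j(a)$. Let $d\le r$ be the largest size of $S_P(a)$ over good places,
attained at $P_0$. Consider the matrix $(p_{i+j})$ with $0\le i\le d$ and
$0\le j\le4r$. By \eqref{eq:local}, its value at any good place has rank at most
$d$. Its minors of order $d+1$ lie in $\calL(5r(r+1)G)\subseteq\calL(JG)$, so they
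are zero by \eqref{eq:zeros}. If $d=0$, we may take $\Sigma(a)=\emptyset$.

Otherwise, the leading minor of order $d$ is nonzero at $P_0$, where it is the
square of a Vandermonde determinant. So there is a monic polynomial
$Q(U)=\sum_{i=0}^dQ_iU^i$ over $F$ with
\begin{equation}
 \sum_{i=0}^dQ_i\,p_{i+j}=0,\qquad0\le j\le4r. \label{eq:recurrence}
\end{equation}
By Cramer's rule, the $Q_i$ are regular at $P_0$. Their values there are the
unique monic solution of the first $d$ equations, which is
$\prod_{y\in S_{P_0}(a)}(U+y)$. Hence $Q$ has nonzero discriminant, and so has
distinct roots $\sigma_1,\dots,\sigma_d\in\bar F$.

Choose $\beta_i\in\bar F$ such that $p_j=\sum_i\beta_i\sigma_i^j$ for $0\le j<d$.
By \eqref{eq:recurrence}, this identity extends to all $j\le4r$. As
$p_{2j}=p_j^2$, we obtain $\sum_i(\beta_i+\beta_i^2)\sigma_i^{2j}=0$ for
$0\le j<d$. The $\sigma_i^2$ are distinct, so each $\beta_i$ is $0$ or $1$. Take
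$\Sigma(a)=\{\sigma_i:\beta_i=1\}$.
\end{proof}

The elements of $\Sigma(a)$ need not lie in $F$. This causes no difficulty, since
we use them only as labels for independent random signs.

\begin{thm}
\label{thm:moment}
Every real linear combination $\psi$ of the characters $\chi_a$, $a\in\Gamma_r$,
satisfies $\|\psi\|_4^4\le9^r\|\psi\|_2^4$.
\end{thm}
\begin{proof}
We use twice the following consequence of the Vandermonde determinant: a subset of
a field with at most $4r$ elements, whose power sums of orders $0,\dots,4r-1$
vanish, is empty.

First, $\Sigma$ is injective on $\Gamma_r$. Suppose that $\Sigma(a)=\Sigma(a')$.
Then $p_j(a)=p_j(a')$ for $j\le4r$. At least $0.8N$ places are good for both $a$
and $a'$, and at each of them \eqref{eq:local} forces $S_P(a)=S_P(a')$. Lemma
\ref{lem:distance}, applied to $a+a'$, gives $a=a'$.

Second, if $a_1,\dots,a_4\in\Gamma_r$ have sum zero, then the symmetric difference
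of $\Sigma(a_1),\dots,\Sigma(a_4)$ has vanishing power sums up to order $4r$. It
is therefore empty.

Write $\psi=\sum_a\hat\psi(a)\chi_a$, and let $\xi_\sigma$ be independent uniform
signs. By the second property,
\[
 \|\psi\|_4^4=\sum_{a_1+\dots+a_4=0}\prod_{i=1}^4\hat\psi(a_i)
 \le\E\Big[\Big(\sum_{a\in\Gamma_r}|\hat\psi(a)|
 \prod_{\sigma\in\Sigma(a)}\xi_\sigma\Big)^4\Big].
\]
The polynomial on the right has degree at most $r$. By injectivity, its second
moment is $\|\psi\|_2^2$. Bonami's lemma \cite[Ch.~9]{odonnell} states that
$\E[B^4]\le9^r\E[B^2]^2$ for every polynomial $B$ of degree at most $r$ in
independent uniform signs, and this completes the proof.
\end{proof}

\section{Error bounds for functions of the source}
\label{sec:functions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) is Lemma \ref{lem:inertias}, with $\gamma=c_n/q=2^{-O(n^2)}$ and
$n=O(t\log t)$. For the other parts, take $c=c_0/80$ and
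$r=\lfloor\frac14\ln(1/\delta)\rfloor\le r_0$. If $r=0$, then $2\delta^{c\eps}>1$
and there is nothing to prove.

Let $r\ge1$ and $\mu(S)\le\delta$. Let $\psi$ be the orthogonal projection of
$\mathbf1_S$ onto the characters in $\Gamma_r$. H\"older's inequality and Theorem
\ref{thm:moment} give
\[
 \|\psi\|_2^2=\langle\mathbf1_S,\psi\rangle\le\mu(S)^{3/4}\,9^{r/4}\|\psi\|_2,
\]
so $\|\psi\|_2^2\le3^r\sqrt\delta\,\mu(S)$. By \eqref{eq:eigen},
\begin{equation}
 \|T\mathbf1_S\|_2^2\le\big(3^r\sqrt\delta+e^{-\eps c_0r/10}\big)\mu(S)
 \le\big(\delta^{1/5}+2\delta^{\eps c_0/40}\big)\mu(S)
 \le4\delta^{2c\eps}\mu(S). \label{eq:contraction}
\end{equation}
Hence $\langle T\mathbf1_S,\mathbf1_S\rangle\le2\delta^{c\eps}\mu(S)$, which is
(iii).

For (ii), let $S_u=f^{-1}(u)$ and $B_u=\hat f^{-1}(u)$ for an arbitrary estimator
$\hat f$. By \eqref{eq:contraction} and the Cauchy--Schwarz inequality,
\[
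 \Pr\{\hat f(Y)=f(X)\}=\sum_u\langle T\mathbf1_{S_u},\mathbf1_{B_u}\rangle
 \le2\delta^{c\eps}\sum_u\sqrt{\mu(S_u)\mu(B_u)}\le2\delta^{c\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sse}]
Apply Theorem \ref{thm:main} with $\delta=\delta_0=4^{-1/(c\eps)}$. Then $T$ has
at least $m^\gamma$ eigenvalues equal to $e^{-\eps/2}\ge1-\eps$, and sets of
measure at most $\delta$ have expansion at least $1/2$. Here
$t=\log_2(1/\eps)+O(1)$, which gives the lower bound. For the upper bound, the set
in \eqref{eq:abs} has at most $\delta m$ vertices when $m$ is large, so
$1/2\le C\sqrt{\eps/\gamma}$.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

A polynomial number of principal inertias close to one does not by itself allow an
observer to guess any function of large min-entropy. For graph partitioning, this
means that the count of large eigenvalues certifies a small non-expanding set only
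when it exceeds a fixed power of the number of vertices. The polynomial threshold
in \cite{abs} cannot be replaced by $m^{o(1)}$.

We have not determined the best exponent. Our lower bound on $\gamma^*(\eps)$ is
quasi-polynomially small in $\eps$, while the upper bound is linear. The main loss
is the constant $c_n$ of Theorem \ref{thm:curves}. We also do not prove a
``Majority is Stablest'' theorem for the source. Such a theorem is what made the
short code useful for integrality gaps, and it would be interesting to have one at
polynomial size.

\appendices
\section{Proof of Theorem \ref{thm:curves}}

We first find many functions of low degree on an $n$-dimensional variety, and then
restrict them to a curve. The notation of this appendix is independent of Sections
\ref{sec:source}--\ref{sec:functions}, apart from that of Theorem
\ref{thm:curves}.

\subsection{The fields}

Let $b=q/2$, $R=\F_q[g_1,\dots,g_n]$ and $K=\operatorname{Frac}R$. Give $g_i$ the
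weight $2^i-1$, and let $\deg$ denote weighted degree on $R$. Consider the additive
polynomials
\[
 \phi(U)=U+g_1U^2+g_2U^4+\dots+g_nU^q,\qquad \phi_0(U)=U+zU^b+U^q.
\]
Use the coordinates $z=g_{n-1}$, $y_i=g_i$ for $i\le n-2$, and $y_{n-1}=g_n+1$.
Then $R=\F_q[y,z]$, and $\phi$ reduces to $\phi_0$ at $y=0$.

Fix $\ell\ge1$. The iterates $\phi^\ell$ and $\phi_0^\ell$ have derivative $1$ and
are therefore separable. Let $L'/K$ and $F'/\F_q(z)$ be their splitting fields,
and put $\mathcal G=\Gal(L'/K)$ and $H=\Gal(F'/\F_q(z))$.

The leading coefficient of $\phi^\ell$ is a power of $g_n$, which is a unit in
$F'[[y]]$. By Hensel's lemma, each root of $\phi_0^\ell$ lifts to a unique root of
$\phi^\ell$ in $F'[[y]]$. We may thus regard $L'$ as a subfield of
$\operatorname{Frac}F'[[y]]$. The action of $H$ on coefficients fixes $R$ and
identifies $H$ with a subgroup of $\mathcal G$.

\begin{lem}
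\label{lem:split}
There is $\theta\in H$, central in $\mathcal G$, that acts on the roots of
$\phi^\ell$ by $x\mapsto x+\phi(x)$. Let $F\subseteq F'$ be its fixed field and
$N=[F:\F_q(z)]$. Then the place $z=0$ splits into $N$ places of degree one in $F$,
and $N\ge b^\ell/(2\ell)$.
\end{lem}
\begin{proof}
The polynomial $\phi_0^\ell$ is monic and remains separable at $z=0$. So this
place is unramified in $F'$, and distinct roots remain distinct at every place
above it. There $x^q\equiv x+\phi_0(x)$, and $x+\phi_0(x)$ is a root whenever $x$
is. Hence all places above $z=0$ have the same Frobenius element $\theta$, which
acts on the roots as $1+\phi_0$. It follows that $z=0$ splits completely in $F$.

By uniqueness of Hensel lifts, $\theta$ acts as $1+\phi$ on the roots of
$\phi^\ell$. It is central because $\mathcal G$ commutes with $\phi$. Its order is
less than $2\ell$, since $(1+\phi)^{2^i}=1+\phi^{2^i}$.

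Finally, take a valuation $v$ on $F'$ with $v(z)=-1$. The Newton polygon of
$\phi_0$ gives a root $x_1$ with $v(x_1)=-1/b$. If $-1/b\le v(x_j)<1/(b-1)$, the
Newton polygon of $\phi_0(U)+x_j$ gives a root $x_{j+1}$ with
$v(x_{j+1})=(1+v(x_j))/b$, which lies in the same range. Thus $x_\ell$ is a root
of $\phi_0^\ell$ whose valuation has denominator exactly $b^\ell$. So
$|H|\ge b^\ell$.
\end{proof}

Let $L\subseteq L'$ be the fixed field of $\theta$, and let $\rho=[L:K]$. Note
that $[\mathcal G:H]=\rho/N$.

To extend the weighted degree to $L'$, put $\pi=1/g_1$ and
$\hat g_i=g_i\pi^{2^i-1}$ for $i\ge2$. The polynomial $\phi(\pi U)/\pi$ has its
coefficients in $\F_q(\hat g_2,\dots,\hat g_n)$. Hence $L'=\kappa'(\pi)$ for a
finite separable extension $\kappa'$ of that field. The order of vanishing at
$\pi=0$ defines a $\mathcal G$-invariant valuation $v_\infty$ on $L'$. It equals
$-\deg$ on $R$, and it equals $1$ on the nonzero roots of $\phi$. Define the
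$\F_q$-vector spaces
\[
 M_w\defined\{\psi\in L:\psi\text{ is integral over }R,\ v_\infty(\psi)\ge-w\}.
\]

\subsection{Functions of low degree}

We recall the facts about top-degree differential forms that we need
\cite[Sec.~1.3]{brion}. Let $\zeta_1,\dots,\zeta_n$ be a separating transcendence
basis of $L'/\F_q$. Every $\psi\in L'$ can be written uniquely as
$\sum_{\nu\in\{0,1\}^n}\psi_\nu^2\zeta^\nu$. The \emph{Cartier operator}
\[
 \calC(\psi\,d\zeta_1\wedge\dots\wedge d\zeta_n)
 \defined\psi_{(1,\dots,1)}\,d\zeta_1\wedge\dots\wedge d\zeta_n
\]
does not depend on the basis. It is additive and nonzero, commutes with
$\mathcal G$, and satisfies $\calC(\psi^2\omega)=\psi\,\calC(\omega)$.

Let $v$ be the valuation of a prime divisor on a normal model of $L'$. If
$\zeta_1$ is a uniformizer and $\zeta_2,\dots,\zeta_n$ reduce to a separating
transcendence basis of the residue field, then
$d\zeta_1\wedge\dots\wedge d\zeta_n$ has order zero at $v$. The operator $\calC$
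preserves forms that are regular at $v$. Factoring out an even power of a
uniformizer therefore gives
\begin{equation}
 \ord_v\calC(\omega)\ge\lfloor(\ord_v\omega)/2\rfloor. \label{eq:cartier}
\end{equation}

We apply this to multiples of
$\Omega\defined g_n^{-2}\,dg_1\wedge\dots\wedge dg_n$. The point of the next lemma
is that the orders of $\Omega$ do not depend on $\ell$.

\begin{lem}
\label{lem:orders}
The form $\Omega$ has order $n-1$ at $v_\infty$. At a valuation of $L'$ above a
height-one prime of $R$, it has order $-2$ if that prime is $(g_n)$, and order $0$
otherwise.
\end{lem}
\begin{proof}
In the coordinates $\pi,\hat g_2,\dots,\hat g_n$, the order at $v_\infty$ is
\[
 2(q-1)-2-\sum_{i=2}^n(2^i-1)=n-1.
\]
Where $g_n$ is invertible, $\phi^\ell$ has a unit leading coefficient and
derivative $1$. The extension is \'etale there, so the order is $0$.

Now let $v$ lie above $(g_n)$, scaled so that $v(g_n)=1$. Work over the completion
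$\hat K=\kappa((g_n))$, where $\kappa=\F_q(g_1,\dots,g_{n-1})$. Modulo $g_n$, the
polynomial $\phi^\ell$ is separable of degree $b^\ell$. By Hensel's lemma, its
roots of nonnegative valuation form a group $V_0$ of order $b^\ell$. They generate
an unramified extension $\hat K_0$ of $\hat K$, with residue field separable over
$\kappa$.

Newton polygons give elements $x_0=0,x_1,\dots,x_\ell$ of $L'$ with
\[
 \phi(x_j)=x_{j-1},\qquad v(x_j)=-b^{-j}\qquad(1\le j\le\ell).
\]
These valuations are negative and distinct, so $x_1,\dots,x_\ell$ are linearly
independent over $\F_2$ modulo $V_0$. Together with $V_0$ they span all
$2^\ell b^\ell=q^\ell$ roots. The completion of $L'$ is therefore
$\hat K_0(x_\ell)$.

Each conjugate of $x_\ell$ over $\hat K_0$ is a root of valuation $-b^{-\ell}$,
and so lies in $x_\ell+V_0$. Thus $[\hat K_0(x_\ell):\hat K_0]\le b^\ell$, while
the ramification index is at least $b^\ell$. The extension is totally ramified,
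and $1/x_\ell$ is a uniformizer. It follows that
$dg_1\wedge\dots\wedge dg_{n-1}\wedge dx_\ell$ has order $-2$.

Let $\partial$ be the extension of $\partial/\partial g_n$ to $L'$.
Differentiating $\phi(x_j)=x_{j-1}$ gives $\partial x_j=\partial x_{j-1}+x_j^q$.
Hence $\partial x_\ell=\sum_{j=1}^\ell x_j^q$, which has valuation $-q/b=-2$. So
\[
 dg_1\wedge\dots\wedge dg_{n-1}\wedge dx_\ell=(g_n^2\,\partial x_\ell)\,\Omega
\]
is a unit multiple of $\Omega$.
\end{proof}

\begin{lem}
\label{lem:many}
We have $\dim M_{2n+1}\ge\rho\big/\big(n!\prod_{i=1}^n(2^i-1)\big)$.
\end{lem}
\begin{proof}
Let $D(\psi)=\calC(\psi\Omega)/\Omega$. This map commutes with $\theta$, so it
preserves $L$. An element is integral over $R$ exactly when it has nonnegative
valuation above every height-one prime. Since $\Omega$ has order $0$ or $-2$
there, \eqref{eq:cartier} shows that $D$ preserves integrality. If
$v_\infty(\psi)\ge-w$ for an integer $w$, then
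\[
 v_\infty(D\psi)\ge\left\lfloor\frac{n-1-w}2\right\rfloor-(n-1)\ge-\frac{w+n}2.
\]
Thus $D(M_w)\subseteq M_{(w+n)/2}$.

Let $u_1,\dots,u_n$ be the reciprocals of an $\F_2$-basis of the roots of $\phi$.
They are fixed by $\theta$ and satisfy the monic equation
$u^{q-1}+g_1u^{q-2}+g_2u^{q-4}+\dots+g_n=0$. Also $v_\infty(u_i)=-1$, so
$u_i\in M_1$. The field $\F_q(u_1,\dots,u_n)$ contains all roots of $\phi$, and
hence contains $K$. So the $u_i$ form a separating transcendence basis of $L'$.

Consider the additive map
\[
 M_w\to\big(M_{(w+2n)/2}\big)^{2^n},\qquad
 \psi\mapsto\big(D(\psi u^\nu)\big)_{\nu\in\{0,1\}^n}.
\]
The monomials $u^\nu$ span $L'$ over its subfield of squares. If $\psi\ne0$ were
in the kernel, $D$ would therefore vanish on $\psi L'=L'$, which is false. So the
map is injective, and $\dim M_w\le2^n\dim M_{(w+2n)/2}$. Iterating gives
\begin{equation}
 \dim M_{2n+2^i}\le2^{ni}\dim M_{2n+1}\qquad(i\ge0). \label{eq:descent}
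\end{equation}

Choose a $K$-basis of $L$ that is integral over $R$. It lies in $M_{w_0}$ for some
$w_0$. Multiplying it by the monomials of $R$ of weight at most $w-w_0$ shows
that, for fixed $\ell$ and $w\to\infty$,
\[
 \dim M_w\ge(1-o(1))\,\frac{\rho\,w^n}{n!\prod_{i=1}^n(2^i-1)}.
\]
Substitute this in \eqref{eq:descent} and let $i\to\infty$.
\end{proof}

\subsection{Restriction to the curve}

Set $w=2n+1$. Let $Z$ be the set of places of $F$ above $z=0$, and let
\[
 G\defined\sum_Q\left\lfloor\frac{w\,e_Q}{b-1}\right\rfloor Q,
\]
where $Q$ runs over the poles of $z$ in $F$ and $e_Q$ is the order of the pole.
Then $\deg G\le wN/(b-1)$. Elements of $M_w$ may vanish identically on the curve,
so we restrict their leading terms.

\begin{lem}
\label{lem:restrict}
We have $\dim M_w\le(w+1)^{n-1}(\rho/N)\dim\calL(G)$.
\end{lem}
\begin{proof}
Let $0\ne\psi\in M_w$. Each conjugate $\sigma\psi$, for $\sigma\in\mathcal G$, is
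integral over $R$ and so belongs to the integrally closed ring $F'[[y]]$. It is
fixed by the central element $\theta$, so it belongs to $F[[y]]$.

Order the monomials in $y$ by total degree and then lexicographically. Let
$y^{\alpha}$, with $\alpha=\alpha(\psi)$, be the least monomial occurring in any
$\sigma\psi$. Let $\beta_\sigma\in F$ be its coefficient in $\sigma\psi$.

The $j$-th elementary symmetric function of the $\sigma\psi$ is an element of $R$
of weighted degree at most $jw$. By the minimality of $\alpha$, its coefficient of
$y^{j\alpha}$ is the $j$-th elementary symmetric function $s_j$ of the
$\beta_\sigma$. Since $z$ has weight $b-1$ and each $y_i$ has weight at least $1$,
\[
 s_j\in\F_q[z],\qquad (b-1)\deg_zs_j\le j(w-|\alpha|).
\]
Some $\beta_\sigma$ is nonzero, so some $s_j$ with $j\ge1$ is nonzero. Hence
$|\alpha|\le w$, which leaves at most $(w+1)^{n-1}$ possible exponents $\alpha$.
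Moreover, each $\beta_\sigma$ is a root of the monic polynomial with coefficients
$s_j$. It is therefore integral over $\F_q[z]$, and its pole at $Q$ has order at
most $we_Q/(b-1)$. That is, $\beta_\sigma\in\calL(G)$.

For $\eta\in H$ we have $\beta_{\eta\sigma}=\eta(\beta_\sigma)$. So all the
$\beta_\sigma$ are determined by those at $\rho/N$ representatives of the cosets
$H\sigma$. Filter $M_w$ by the value of $\alpha(\psi)$. Taking these coefficients
embeds each successive quotient $\F_q$-linearly in $\calL(G)^{\rho/N}$, and the
bound follows.
\end{proof}

Lemmas \ref{lem:many} and \ref{lem:restrict} give $\dim\calL(G)\ge c_nN$. By Lemma
\ref{lem:split}, $Z$ consists of $N$ places of degree one, and $N\to\infty$ as
$\ell\to\infty$. This proves Theorem \ref{thm:curves}.

\end{document}
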